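\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mpls}{\mathrm{mpls}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{question}{Question}

\title{A dynamical formula for the spectral invariant of an arbitrary Hamiltonian on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

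\begin{document}
\maketitle

\begin{abstract}
Humili\`ere, Le Roux and Seyfaddini expressed the spectral invariant $c$ of an autonomous Hamiltonian, on the plane or on a closed aspherical surface, as a minimax $\cN$ of the action over unlinked sets of fixed points. We prove a formula which holds for every smooth Hamiltonian, time-dependent and possibly degenerate: $c$ is the minimax of the action over the maximal positively linked sets of fixed points. We also answer their question whether $c=\cN$ in general: one always has $\cN\leq c$, but $\cN/c$ can be arbitrarily small.

The main step, valid on closed aspherical manifolds of any dimension, is that Connery-Grigg's PSS-image spectral invariants equal the usual ones. As by-products, we disprove a conjectural formula of Le Calvez for the spectral norm and show that on closed aspherical surfaces $c$ does not depend on the coefficient field.
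\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be the plane or a closed symplectic surface of positive genus, and let $C^\infty([0,1]\times\Sigma)$ be the space of compactly supported Hamiltonians. The constructions of Viterbo \cite{viterbo} on the plane and of Schwarz \cite{schwarz} on closed surfaces attach to each Hamiltonian $H$ a number $c(H)$, the spectral invariant of the fundamental class. Unless stated otherwise, coefficients are in $\Z_2$. The number $c(H)$ is the action of a fixed point of $\phi^1_H$, but its definition does not tell us how to recognize this fixed point from the dynamics.

Humili\`ere, Le Roux and Seyfaddini \cite{HLS} proposed an answer, guided by Le Calvez's transverse foliations \cite{lecalvez}. They set
$$\cN(H)=\inf_{X}\ \sup_{x\in X}\cA_H(x),$$
where $\cA_H$ is the action and $X$ ranges over the maximal negative unlinked sets of fixed points. Their main theorem is that $c(H)=\cN(H)$ when $H$ is autonomous, and they asked whether this holds for all $H$.

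The closest later work is that of Connery-Grigg \cite{CG}. He introduced a variant $c_{im}\geq c$, defined by minimizing the action only over those Floer cycles which are images of chain-level PSS maps. For non-degenerate Hamiltonians on closed surfaces he computed $c_{im}$ as a minimax over positive braids of orbits of a fixed Conley--Zehnder index. He observed that $c_{im}=c$ in the autonomous setting of \cite{HLS}. To our knowledge, neither this equality nor a dynamical formula for $c$ itself was known for general Hamiltonians. See also Morabito \cite{morabito} for linking numbers in the Morse theory of generating functions.

In this article we give such a formula for all smooth Hamiltonians, and we settle the question of \cite{HLS}.

\subsection{The invariant $\cP$}

A finite set of contractible fixed points of $\phi^1_H$ traces out a braid. We call the set \emph{positively linked} if this braid can be obtained from the trivial one by a deformation in which strands cross each other only positively, or not at all. This is the notion of positivity of \cite{CG}; see Definition \ref{def:positive}. An infinite set is positively linked if its finite subsets are. Let $\mpls(H)$ be the family of maximal positively linked sets, and put
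$$\cP(H)=\inf_{X\in\mpls(H)}\ \sup_{x\in X}\cA_H(x).$$
Only braids and actions enter this definition. Following \cite{HLS}, call a contractible fixed point \emph{negative} if its rotation number is $\leq0$. We define $\cP^-(H)$ in the same way as $\cP(H)$, using the sets which are maximal among positively linked sets of negative fixed points. Our main result is the following.

\begin{theo}\label{theo:main}
For every $H\in C^\infty([0,1]\times\Sigma)$ we have $c(H)=\cP(H)=\cP^-(H)$.
\end{theo}

For autonomous $H$, the sets defining $\cP^-$ are exactly those defining $\cN$ (Section \ref{sec:autonomous}). Thus Theorem \ref{theo:main} contains the main theorem of \cite{HLS}.

In general unlinked sets do not suffice. This also affects a conjecture of Le Calvez, recorded in \cite{HLS}, according to which the spectral norm $\gamma(H)$ should equal
$$\Lambda(H)=\inf\Big\{\sup_X\cA_H-\inf_X\cA_H\ :\ X\text{ a maximal unlinked set}\Big\}.$$
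Here $\gamma(H)=c(H)+c(\bar H)$, with $\bar H(t,x)=-H(1-t,x)$.

\begin{theo}\label{theo:N}
\begin{enumerate}
\item For every $H\in C^\infty([0,1]\times\Sigma)$ we have $\cN(H)\leq c(H)$.
\item For every disk in $\Sigma$ and every $\eps>0$, there is a Hamiltonian $H$ supported in this disk such that
$$\gamma(H)\geq c(H)>0,\qquad \cN(H)\leq\eps\,c(H),\qquad\Lambda(H)\leq\eps\,\gamma(H).$$
\end{enumerate}
\end{theo}

The autonomous theorem of \cite{HLS} is deduced from a uniqueness statement for \emph{formal} spectral invariants, that is, functions satisfying spectrality, non-triviality, continuity and a max formula. Our proof uses Floer theory and does not extend that statement.

\begin{question}
Does every formal spectral invariant coincide with $\cP$?
\end{question}

\subsection{Optimal continuation maps}

The main new ingredient is not specific to surfaces.

\begin{theo}\label{theo:optimal}
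Let $M$ be a closed aspherical symplectic manifold or the two-sphere. Let $H$ be non-degenerate and let $J$ be regular for $H$. There is a continuation map $\Pi$ from the Floer complex $CF_*(H,J)$ to itself which does not increase the action and which vanishes on all boundaries.
\end{theo}

If $\sigma$ is a cycle, then $\Pi\sigma$ is homologous to $\sigma$ and depends only on the class of $\sigma$. Hence $\Pi\sigma$ has the least possible action in this class. A chain-level PSS map followed by a continuation map is again a chain-level PSS map, so we obtain:

\begin{corol}\label{corol:cim}
On these manifolds, the PSS-image spectral invariant of every non-zero class equals its Oh--Schwarz spectral invariant.
\end{corol}

\subsection{Further consequences}

\subsubsection*{The spectral norm.}
Define \emph{negatively linked} sets by reversing the sign of the crossings. Passing from $H$ to $\bar H$ reverses time in each orbit and changes the sign of its action. Theorem \ref{theo:main} therefore gives the following replacement for Le Calvez's formula.

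\begin{corol}
$\gamma(H)=\inf_{X,Y}\big(\sup_X\cA_H-\inf_Y\cA_H\big)$, where $X$ ranges over the maximal positively linked sets and $Y$ over the maximal negatively linked sets.
\end{corol}

\subsubsection*{Coefficients.}
Let $c_\F$ be the spectral invariant defined over a field $\F$. In Section \ref{sec:byproducts} we prove:

\begin{prop}\label{prop:fields}
If $\Sigma$ is closed, then $c_\F=c$ for every field $\F$.
\end{prop}

\subsubsection*{The sphere.}
Connery-Grigg's formula for $c_{im}$ is also valid on $\sph^2$. By Corollary \ref{corol:cim}, it computes Oh's invariant \cite{oh}: for non-degenerate $H$ on $\sph^2$, the number $c(H)$ is the minimax of the action over the capped braids which are maximal among positive capped braids of orbits in the degree of the fundamental class.

\subsection{An overview of the proof of Theorem \ref{theo:main}}

The disks counted by a PSS map intersect each other positively. Conversely, a positively linked set bounds such disks for a suitable choice of PSS data. Both ideas come from \cite{CG}, and they lead to $c\leq\cP$. The difficulty is the opposite inequality, since a Floer cycle of least action has no evident reason to be positively linked. Theorem \ref{theo:optimal} provides one that is.

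To prove Theorem \ref{theo:optimal}, we measure a perturbation of Floer's equation by the $L^2$ norm of its gradient rather than by a Hofer-type norm. With this cost, a Floer trajectory of energy $E$ can be run backwards by a perturbation under which \emph{no} solution gains more than $E+\eps$ in action. (In finite dimensions, this is the familiar computation of the Freidlin--Wentzell quasi-potential of a gradient flow \cite{FW}.) Reversing a trajectory which realizes the shortest bar of the barcode gives a continuation map which kills that bar and preserves the filtration. The remaining complex is computed by Gaussian elimination. We show that its new differentials can be reversed just as sharply, by composing two of the earlier maps, and we conclude by induction.

To remove the index and the non-degeneracy assumption, we show that each fixed point of action greater than $c(H)$ has negative linking number with a point of the optimal cycle. Unlike maximality, this property passes to limits.

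\subsection*{Organization of the paper}
Sections \ref{sec:defP} and \ref{sec:floer} contain the topological and Floer-theoretic preliminaries. Theorem \ref{theo:optimal} is proved in Section \ref{sec:optimal}. Section \ref{sec:main} contains the proofs of Theorem \ref{theo:main}, of the first part of Theorem \ref{theo:N} and of Proposition \ref{prop:fields}. The second part of Theorem \ref{theo:N} is proved in Section \ref{sec:counter}.

\section{Preliminaries: positively linked sets}\label{sec:defP}

We use the conventions of \cite{HLS}: $\omega(X_H,\cdot)=-dH$, and
$$\cA_H(x)=\int_0^1H(t,x(t))\,dt-\int_\D u^*\omega,$$
where $u$ is a capping disk of the loop $x$. We identify a contractible fixed point $x$ with its trajectory $x(t)=\phi_H^t(x)$; from now on all fixed points and orbits are contractible. The rotation number $\rho(x)$ is the translation number of the linearized flow acting on directions, in a trivialization over a capping disk. Reparametrizing time changes none of our invariants, so we assume that Hamiltonians are $1$-periodic in time.

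\subsection{Definitions}

Let $x\neq y$ be fixed points with capping disks $u_x,u_y:\D\to\Sigma$. The \emph{linking number} $\ell(x,y)$ is the algebraic intersection number of the graphs of $u_x$ and $u_y$ in $\D\times\Sigma$. A transverse intersection over $w\in\D$ has the sign of $\det(du_x(w)-du_y(w))$. Since $\pi_2(\Sigma)=0$, the linking number does not depend on the disks. In the plane it is the winding number of $x(t)-y(t)$ around $0$.

\begin{defi}\label{def:positive}
A finite set $F$ of fixed points is \emph{positively linked} if there are capping disks $(u_x)_{x\in F}$ such that all intersections between any two of their graphs are transverse and positive. An arbitrary set of fixed points is positively linked if all its finite subsets are.
\end{defi}

In a positively linked set all linking numbers are $\geq0$. By Zorn's lemma, every positively linked set lies in a maximal one, and the same holds among sets of negative fixed points. Thus $\cP$ and $\cP^-$ are well defined.

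A set is \emph{unlinked} if $(\phi^t_H)$ is homotopic, with fixed end-points, to an isotopy which fixes each of its points. We need the following facts from \cite[Section 2 and Appendix]{HLS}.
\begin{itemize}
\item[(U1)] A set is unlinked if and only if each of its finite subsets traces out the trivial braid, that is, admits capping disks with disjoint graphs.
\item[(U2)] Every unlinked set lies in a maximal one. Every negative unlinked set (an unlinked set of negative fixed points) lies in a maximal negative unlinked set.
\end{itemize}
By (U1), a set is unlinked if and only if it is positively linked and all its linking numbers vanish.

\begin{lemma}\label{lem:stability}
Let $H_k\to H$ in $C^\infty$, and for $1\leq i\leq m$ let $x^i_k$ be fixed points of $\phi^1_{H_k}$ converging to $x^i$. Then the $x^i$ are fixed points of $\phi^1_H$, and the actions and rotation numbers converge. If the $x^i$ are distinct, then for large $k$ the sets $\{x_k^i\}_i$ and $\{x^i\}_i$ have the same linking numbers, and one is positively linked if and only if the other is.
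\end{lemma}

\begin{proof}
The trajectories and the linearized flows converge, and the translation number is continuous. If the $x^i$ are distinct, the two braids are isotopic for large $k$. Attaching the isotopy to the capping disks creates no intersection.
\end{proof}

\subsection{Example: autonomous Hamiltonians}\label{sec:autonomous}

Let $H$ be autonomous. A non-constant orbit $x$ runs $k\neq0$ times around the boundary of a closed disk $D(x)$. Then $\rho(x)=k$, and $\ell(x,y)=k$ for every other fixed point $y\in D(x)$. So if $X$ is a positively linked set of negative fixed points, then $X\cap D(x)=\{x\}$ for every non-constant $x\in X$. By \cite[Section 2.1]{HLS}, this last condition characterizes the unlinked sets of an autonomous flow. Hence $\cP^-(H)$ and $\cN(H)$ are defined by the same family of sets.

\section{Preliminaries: continuation maps and caps}\label{sec:floer}

\subsection{The standard constructions}\label{sec:standard}

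Let $(M,\omega)$ be closed and aspherical. We refer to \cite{AD,MS,PSS,schwarz} for the facts recalled in this subsection. Let $(H,J)$ be a regular pair; in particular $H$ is non-degenerate. The complex $CF_*(H,J)$ is generated by the orbits and graded by the Conley--Zehnder index $\mu$, normalized to be the Morse index for small Morse functions. The action $\cA_H(\sigma)$ of a chain is the largest action of an orbit occurring in it, and $c(H)$ is the least action of a cycle representing the fundamental class. On a surface we have \cite[Section 2.2]{HLS}
\begin{equation}\label{eq:index}
\mu(x)\geq2\ \Longrightarrow\ \rho(x)\leq0,\qquad\qquad \rho(x)<1\ \Longrightarrow\ \mu(x)\geq0 .
\end{equation}

We consider finite energy solutions $u:\R\times\sph^1\to M$ of
\begin{equation}\label{eq:floer}
\partial_su+J_{s,t}\,\partial_tu+\nabla H_{s,t}(u)=0,
\end{equation}
where gradients refer to the metric $\omega(\cdot,J_{s,t}\cdot)$ and the \emph{datum} $(H_s,J_s)$ is independent of $s$ near each end. Floer trajectories are the solutions for the constant datum $(H,J)$. Action and index do not increase along them.

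For a regular datum whose ends are regular pairs, counting solutions of index $0$ defines a \emph{continuation map}. The constant datum gives the identity. For a regular path of data with continuation maps $\Phi_0$ and $\Phi_1$ at its end-points, counting solutions of index $-1$ defines a map $h$ of degree $1$ with $\Phi_1-\Phi_0=\partial h+h\partial$.

Now let $M=\Sigma$ be a closed surface. A datum is \emph{incoming} if it equals $(H,J)$ for $s\gg0$ and $(0,J_0)$ for $s\ll0$, with $J_0$ independent of $t$. Its solutions extend smoothly over the point $s=-\infty$, and we call them \emph{incoming caps}. \emph{Outgoing} data and caps are defined by exchanging the two ends. An incoming cap asymptotic to $x$ has index $2-\mu(x)$, and an outgoing one has index $\mu(x)$.
\begin{itemize}
\item[(F1)] For a regular incoming datum, counting caps of index $0$ gives a cycle representing the fundamental class, which we call a \emph{PSS cycle}.
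\item[(F2)] For a regular outgoing datum and a generic $p\in\Sigma$, counting caps $v$ of index $2$ with $v(+\infty)=p$ gives a cocycle $\xi:CF_2(H,J)\to\Z_2$ which takes the value $1$ on the fundamental class.
\item[(F3)] (Gluing) Concatenating regular data along a long enough neck composes the corresponding counts at the chain level. In particular, compositions of continuation maps are continuation maps (in any dimension), and continuation maps send PSS cycles to PSS cycles.
\item[(F4)] (Compactness) Every incoming or outgoing datum $\cD$ is a $C^\infty$ limit of regular data $\cD_k$ which agree with it outside a fixed compact set. Caps for $\cD_k$ asymptotic to a fixed orbit have a subsequence converging to a cap for $\cD$, joined to that orbit by a possibly empty chain of Floer trajectories.
\end{itemize}

We also use unique continuation \cite{FHS}. Two solutions of \eqref{eq:floer} which agree to infinite order at a point are equal, and a non-zero element of the kernel or cokernel of the linearized operator has isolated zeros.

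\begin{lemma}\label{lem:rank}
Let $v$ solve \eqref{eq:floer}. There is an arbitrarily small change of $H_{s,t}$, compactly supported near the graph of $v$, after which $v$ is still a solution and its linearized operator is injective or surjective.
\end{lemma}

\begin{proof}
Adding a function which vanishes to first order along the graph keeps $v$ a solution. It replaces the linearized operator $D$ by $D+S$, where the Hessian $S$ can be any compactly supported field of symmetric endomorphisms of $v^*TM$. Suppose that $\xi\in\ker D$ and $\eta\in\ker D^*$ are both non-zero. Near a point where neither vanishes, choose $S$ with $\int\langle S\xi,\eta\rangle\neq0$. The induced map $\ker D\to\operatorname{coker}D$ is then non-zero, so $\dim\ker(D+\tau S)<\dim\ker D$ for small $\tau\neq0$. Finitely many such steps prove the lemma.
\end{proof}

\subsection{Caps and positively linked sets}

In this subsection $M=\Sigma$. The next two lemmas are essentially contained in \cite{CG}. We prove them in the form that we need. The data are not assumed regular.

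\begin{lemma}\label{lem:positivity}
The graphs of two distinct solutions of \eqref{eq:floer}, for the same datum, have isolated intersections, each of positive multiplicity; for caps this includes the added point. Moreover, the orbits which admit an incoming cap for a given datum form a positively linked set.
\end{lemma}

\begin{proof}
Near an intersection over $w_0$, the difference $d$ of the two solutions in a chart satisfies a linear Cauchy--Riemann equation with smooth coefficients. By unique continuation its Taylor series at $w_0$ is non-zero. The term of lowest order is holomorphic for the complex structure at the intersection point, so it has the form $a(w-w_0)^k$ with $k\geq1$. Hence the zero is isolated, its multiplicity is $k$, and $d$ has positive Jacobian on a punctured neighborhood of $w_0$.

For the second statement choose one cap for each orbit. Their graphs are disjoint for large $s$, so we can truncate them to capping disks with the same finitely many intersections. Near a point where several graphs meet, translate these graphs by small distinct constants, cut off away from the point. All new intersections lie where the cut-off equals $1$ and the Jacobian of the difference is positive.
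\end{proof}

\begin{lemma}\label{lem:design}
If $F$ is a positively linked set of orbits, there is an incoming datum for which each $x\in F$ has a cap. If $F$ is unlinked, there is an outgoing datum for which the orbits of $F$ have caps with disjoint graphs.
\end{lemma}

\begin{proof}
Take disks as in Definition \ref{def:positive}. After a small perturbation, the intersections are double points lying over distinct points of $\D\setminus\{0\}$. Reparametrizing the radius gives maps $u_x:\R\times\sph^1\to\Sigma$, constant for $s\ll0$ and equal to $x(t)$ for $s\gg0$, with the same transverse positive double points. After a $C^1$-small change, the two maps $u_x,u_y$ meeting at a double point are affine near it, in a Darboux chart. Since $u_x-u_y$ preserves orientation there, it is holomorphic for a constant $\omega$-compatible complex structure. Choose $J_{s,t}$ equal to this structure near each double point, and as required near the ends.

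It remains to find $H_{s,t}$ with
$$\nabla H_{s,t}(u_x(s,t))=-\partial_su_x-J_{s,t}\,\partial_tu_x\qquad\text{for all }x\in F.$$
This condition is affine and involves no derivative of $H_{s,t}$ in $(s,t)$, so by a partition of unity it suffices to solve it locally in $(s,t)$. Near the ends take $0$ and $H$. Near a single sheet take a function which is linear in a chart for each $(s,t)$, and cut it off. Near a double point the right-hand side is the same constant vector on both sheets, so one linear function serves for both.

In the unlinked case, start from disks with disjoint graphs, reverse $s$, and argue in the same way. There are then no double points.
\end{proof}

\section{Proof of Theorem \ref{theo:optimal}}\label{sec:optimal}

We assume that $M$ is aspherical until Section \ref{sec:sphere}. Consider a complex $(C,\partial)$ over $\Z_2$ with a finite homogeneous basis $B$ and a function $\cA:B\to\R$. For a linear map $f:C\to C$, let $f_{yx}$ be the coefficient of $y$ in $f(x)$, and put
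$$|f|=\max\{\cA(y)-\cA(x)\ :\ f_{yx}\neq0\},\qquad |0|=-\infty .$$
Then $|fg|\leq|f|+|g|$ and $|f+g|\leq\max(|f|,|g|)$. Let $E_{yx}$ be the map sending $x$ to $y$ and the other basis elements to $0$. We will use the genericity condition
\begin{itemize}
\item[(G)] the numbers $\cA(z)-\cA(x)$, for the pairs $(z,x)$ with $\deg z=\deg x+1$, are pairwise distinct.
\end{itemize}
Under (G), a non-zero map $f$ of degree $\pm1$ has a unique \emph{leading term} $E_{yx}$, characterized by $|f-E_{yx}|<|f|$.

Let $\cS$ be a set of chain maps $C\to C$ of degree $0$ which contains $1$ and is closed under composition. A map $h$ of degree $1$ is \emph{realizable} if $1+\partial h+h\partial\in\cS$. A pair $(z,x)$ is \emph{reversible} if some realizable $h$ has leading term $E_{zx}$. The theorem follows from two propositions, whose proofs we postpone.

\begin{prop}\label{prop:reversal}
Suppose that $C=CF_*(H,J)$ satisfies (G), and let $\cS$ be the set of its continuation maps to itself. Then every pair $(z,x)$ with $\partial_{xz}\neq0$ is reversible.
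\end{prop}

\begin{prop}\label{prop:algebra}
Let $(C,\partial,\cA,\cS)$ be as above, with (G) and $|\partial|<0$. If every pair $(z,x)$ with $\partial_{xz}\neq0$ is reversible, then there is $\Pi\in\cS$ with $|\Pi|\leq0$ and $\Pi\partial=0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:optimal}]
If (G) holds, combine the two propositions. In general, add to $H$ a $C^2$-small function which is constant near the graph of each orbit, with generic constants. The result $H'$ has the same orbits and satisfies (G). Let $\Pi'$ be the map obtained for $H'$ and a regular $J'$. Given $\eps>0$, if $H'$ is close enough to $H$ there are continuation maps $\Psi$ from $(H,J)$ to $(H',J')$ and $\Psi'$ in the other direction which raise the action by at most $\eps$. Then $\Pi=\Psi'\Pi'\Psi$ is a continuation map with $\Pi\partial=0$ and $|\Pi|\leq2\eps$. As $H$ has finitely many action differences, $|\Pi|\leq0$ when $\eps$ is small.
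\end{proof}

\subsection{Reversing a Floer trajectory}

Write $G(v)=J_t\partial_tv+\nabla H_t(v)$ for the $L^2$ gradient of $\cA_H$. For a compactly supported function $K$ on $\R\times\sph^1\times M$, the equation of the datum $(H+K,J)$ reads
\begin{equation}\label{eq:K}
\partial_sv+G(v)+\nabla K_{s,t}(v)=0 .
\end{equation}
Define the \emph{cost} of $K$ by
$$I(K)=\frac14\int_{\R\times\sph^1}\max_M|\nabla K_{s,t}|^2\,ds\,dt .$$
It is a convex function of $K$. Along a solution of \eqref{eq:K},
$$\frac{d}{ds}\cA_H(v(s,\cdot))=\int_{\sph^1}\Big(-|G|^2-\langle G,\nabla K\rangle\Big)dt\ \leq\ \frac14\int_{\sph^1}|\nabla K|^2dt .$$
Therefore every solution, going from an orbit $y_-$ to an orbit $y_+$, satisfies
\begin{equation}\label{eq:gain}
\cA_H(y_+)-\cA_H(y_-)\leq I(K).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:reversal}]
Since $\partial_{xz}\neq0$, there is a Floer trajectory $u$ from $z$ to $x$. Its energy is $e=\cA_H(z)-\cA_H(x)$. Choose $e'>e$ so that no difference of two actions lies in $(e,e']$.

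\medskip\noindent\textbf{Step I:} There is $K$ with $I(K)<e'$ for which \eqref{eq:K} has a solution from $x$ to $z$.

For a map $v$, set $\nu=-\partial_sv-G(v)$. If $v(s,t)=u(-s,t)$, then $G(v)=\partial_sv$. Hence $\nu=-2\partial_sv$ and $\frac14\int|\nu|^2=e$. Since $u$ converges exponentially at both ends, we can cut this map off so that $v(s,\cdot)=x$ for $s\ll0$ and $v(s,\cdot)=z$ for $s\gg0$, while keeping $\frac14\int|\nu|^2<e'$. Now $\nu$ has compact support.

For small $\delta>0$, choose a logarithmic cut-off $\chi:[0,\infty)\to[0,1]$, equal to $1$ near $0$, supported in $[0,\delta)$, and with $|r\chi'(r)|\leq\delta$. Define
$$K_{s,t}\big(\exp_{v(s,t)}\zeta\big)=\chi(|\zeta|)\,\langle\nu(s,t),\zeta\rangle\qquad\text{for }|\zeta|<\delta,$$
and extend by zero. Then $\nabla K_{s,t}(v)=\nu$, so $v$ solves \eqref{eq:K}. Moreover $\max_M|\nabla K_{s,t}|\leq(1+O(\delta))|\nu(s,t)|$, uniformly in $(s,t)$. Thus $I(K)<e'$ for small $\delta$.

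\medskip\noindent\textbf{Step II:} There is a regular path in $\{I<e'\}$, with regular end-points $K^-$ and $K^+$, along which there is exactly one solution from $x$ to $z$.

The solution $v$ has index $-1$. By Lemma \ref{lem:rank} we may assume that its linearized operator is injective, so that the cokernel is a line. Choose a compactly supported $L$ such that $\nabla L(v)$ spans this cokernel. Then $(0,v)$ is a regular solution of the parametrized problem for the family $\lambda\mapsto K+\lambda L$. By the implicit function theorem, for every small $K'$ the family $K+K'+\lambda L$ has a solution $(\lambda',v')$ close to $(0,v)$. We take $K'$ supported in a fixed region $\{|s|\leq R\}$.

For generic $K'$ this family is regular, and its solutions from $x$ to $z$ with $|\lambda|\leq1$ are finite in number. Generically they also occur at distinct values of $\lambda$. Indeed, two distinct solutions for the same $\lambda$ differ on a dense open set of points $(s,t)$, over which $\nabla K'$ can be varied independently along their two graphs. By unique continuation for the cokernels, the universal space of such pairs is cut out transversally. Its generic fiber over $K'$ has dimension $1-1-1<0$, and so is empty.

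Now restrict the family to a short interval around $\lambda'$ whose end-points are regular. All the changes made to $K$ were arbitrarily small, so the cost stays below $e'$.

\medskip\noindent\textbf{Step III:} Conclusion.

Since $I$ is convex, we can join $0$ to $K^-$ by a regular path in $\{I<e'\}$. Let $h^-$ be the chain homotopy of this path, and let $h^0$ be that of the path from Step II. Both $h^-$ and $h^-+h^0$ are realizable, by the continuation maps of $K^-$ and $K^+$ respectively. By \eqref{eq:gain} and the choice of $e'$, both raise the action by at most $e$. Since $h^0_{zx}=1$, one of them has a non-zero $(z,x)$ entry. By (G), its leading term is $E_{zx}$.
\end{proof}

\subsection{Cancelling the bars}

We remove the shortest bar by Gaussian elimination, as in the reduction of a filtered complex to its normal form \cite{barannikov}. The point is that reversibility survives this operation.

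\begin{proof}[Proof of Proposition \ref{prop:algebra}]
We argue by induction on the cardinality of $B$. If $\partial=0$, take $\Pi=1$. Otherwise let $E_{ab}$ be the leading term of $\partial$, and put $\beta=\cA(b)-\cA(a)=-|\partial|>0$. Let $\bar C$ be the span of $\bar B=B\setminus\{a,b\}$, and let $q=1+E_{aa}+E_{bb}$ be the coordinate projection onto $\bar C$. For maps of degree $0$, write $f\approx g$ if $|f-g|<0$.

\medskip\noindent\textbf{Step I:} The reduced complex.

Let $\pi:C\to\bar C$ be the projection along the subcomplex spanned by $b$ and $\partial b$. We have $\pi(b)=0$ and $\pi(a)=a+\partial b$, and the latter has action less than $\cA(a)$. So $\pi\approx q$. The map $\pi$ is a chain map for the differential $\bar\partial=\pi\partial|_{\bar C}$, which satisfies $|\bar\partial|<0$ and
\begin{equation}\label{eq:gauss}
\bar\partial_{xz}=\partial_{xz}+\partial_{xb}\,\partial_{az}.
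\end{equation}

Take a realizable $h$ with leading term $E_{ba}$. Then $\partial h\approx E_{aa}$ and $h\partial\approx E_{bb}$, so the element $1+\partial h+h\partial$ of $\cS$ is $\approx q$. Since $C$ has finitely many endomorphisms, some positive power $P\in\cS$ of this element is idempotent, and $P\approx q$. When $B$ is ordered by action, $P$ is triangular with diagonal $q$. Being idempotent, it has rank $\dim\bar C$.

Put $p=\pi P$. This is a chain map with $p\approx q$, so $p|_{\bar C}$ is invertible and its inverse is $\approx1$. Put $\iota=P\circ(p|_{\bar C})^{-1}:\bar C\to C$. Then $p\iota=1$, and comparing ranks shows that $\iota$ maps onto the image of $P$. Thus $\iota$ is the inverse of the restriction of $p$ to this subcomplex. It follows that $\iota$ is a chain map and that $\iota p=P$. Also, $\iota\approx q|_{\bar C}$.

The set $\bar\cS=\{p\Phi\iota:\Phi\in\cS\}$ contains $1$, and it is closed under composition because $\iota p\in\cS$. If $h$ is realizable for $\cS$, then $ph\iota$ is realizable for $\bar\cS$. If moreover $h$ has leading term $E_{zx}$ with $x,z\in\bar B$, then so does $ph\iota$. Hence a pair in $\bar B$ which is reversible in $C$ is reversible in $\bar C$.

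\medskip\noindent\textbf{Step II:} Every pair $(z,x)$ with $\bar\partial_{xz}\neq0$ is reversible in $\bar C$.

If $\partial_{xz}\neq0$, this follows from Step I. Otherwise $\partial_{xb}=\partial_{az}=1$ by \eqref{eq:gauss}. Choose realizable maps $h_1$ and $h_2$ with leading terms $E_{bx}$ and $E_{za}$. Since $E_{ab}$ is the leading term of $\partial$, we have $|h_1|>\beta$ and $|h_2|>\beta$. The identity
$$(1+\partial h_2+h_2\partial)(1+\partial h_1+h_1\partial)=1+\partial h+h\partial,\qquad h=h_1+h_2+h_2\partial h_1+h_2h_1\partial,$$
shows that this $h$ is realizable. Put $m=|h_1|+|h_2|-\beta=\cA(z)-\cA(x)$, and compute modulo maps $f$ with $|f|<m$. Then $h_1$ and $h_2$ vanish, while
$$h_2\partial h_1\equiv E_{za}E_{ab}E_{bx}=E_{zx},\qquad h_2h_1\partial\equiv E_{za}E_{bx}E_{ab}=0 .$$
So $h$ has leading term $E_{zx}$. The pair is therefore reversible in $C$, and hence in $\bar C$.

\medskip\noindent\textbf{Step III:} Conclusion.

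By induction there is $\bar\Pi=p\Phi\iota\in\bar\cS$ with $|\bar\Pi|\leq0$ and $\bar\Pi\bar\partial=0$. Then $\Pi=\iota\bar\Pi p=P\Phi P$ belongs to $\cS$. It satisfies $|\Pi|\leq0$ and $\Pi\partial=\iota\bar\Pi\bar\partial p=0$.
\end{proof}

\subsection{The sphere}\label{sec:sphere}

On $\sph^2$ the basis $B$ consists of capped orbits. Recapping is a free action of $\Z$ with finite quotient, and a generator shifts the degree by $4$ and the action by a constant. All the maps above commute with this action. We let $E_{yx}$ denote the equivariant map sending $x$ to $y$ and killing the other recapping classes, and in (G) we consider pairs up to simultaneous recapping. Such a pair is determined by its two underlying orbits, which are distinct by parity, so (G) is achieved by the same perturbation.

The estimate \eqref{eq:gain} holds with cappings carried along solutions. Monotonicity excludes bubbling in the moduli spaces of dimension at most one that we use. So the proof of Proposition \ref{prop:reversal} is unchanged. In Proposition \ref{prop:algebra} we remove the whole recapping classes of $a$ and $b$, count ranks degree by degree, and use induction on the cardinality of $B/\Z$. There are still finitely many equivariant maps of degree $0$, so the idempotent $P$ exists. This completes the proof of Theorem \ref{theo:optimal}.

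\section{Proof of Theorem \ref{theo:main}}\label{sec:main}

We proceed in three stages: non-degenerate Hamiltonians on a closed surface, arbitrary Hamiltonians on a closed surface, and the plane.

\subsection{Two lemmas for non-degenerate Hamiltonians}

Here $\Sigma$ is closed and $(H,J)$ is a regular pair.

\begin{lemma}\label{lem:A}
For every positively linked set $F$ there is a negative fixed point $y$ such that $\cA_H(y)\geq c(H)$ and $F\cup\{y\}$ is positively linked.
\end{lemma}

\begin{proof}
Let $\cD$ be an incoming datum given by Lemma \ref{lem:design}, and approximate it by regular data $\cD_k$. The PSS cycle of $\cD_k$ contains an orbit of index $2$ and action at least $c(H)$. After passing to a subsequence, this orbit $y_0$ does not depend on $k$. By (F4) there is a cap for $\cD$ asymptotic to an orbit $y$, followed by a chain of Floer trajectories from $y$ to $y_0$. Thus $\cA_H(y)\geq c(H)$ and $\mu(y)\geq2$, and $y$ is negative by \eqref{eq:index}. All orbits of $F\cup\{y\}$ have caps for $\cD$, so Lemma \ref{lem:positivity} applies.
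\end{proof}

For Theorem \ref{theo:main} the next lemma is needed only with $F$ empty. The general case is used for Theorem \ref{theo:N}.

\begin{lemma}\label{lem:B}
Let $\sigma$ be a cycle representing the fundamental class, and let $y$ be an orbit with $\cA_H(y)>\cA_H(\sigma)$. Let $F\not\ni y$ be a set of orbits of index $\geq0$ such that $F\cup\{y\}$ is unlinked. Then some orbit $x$ of $\sigma$ satisfies $\ell(x,y)<0$, $x\notin F$, and $\ell(x,z)\leq0$ for all $z\in F$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:design} there is an outgoing datum $\cD$ with disjoint caps $v_y$ and $v_z$, $z\in F$. By Lemma \ref{lem:rank} we may assume that the linearized operators at the $v_z$ are surjective. Put $p=v_y(+\infty)$, and choose regular data $\cD_k\to\cD$ and generic points $p_k\to p$. By (F2), some orbit $x$ of $\sigma$ has an outgoing cap $v_k$ for $\cD_k$ with $v_k(+\infty)=p_k$. We may assume that $x$ is independent of $k$. In the limit we obtain Floer trajectories joining orbits $x=x_0,x_1,\dots,x_r$, with $r\geq0$, and an outgoing cap $v$ of $x_r$ for $\cD$ with $v(+\infty)=p$. Each $x_i$ has action at most $\cA_H(\sigma)$, so $x_i\neq y$.

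The trajectory from $x_{i-1}$ to $x_i$ has intersection number $\ell(x_i,y)-\ell(x_{i-1},y)$ with the constant trajectory at $y$. By Lemma \ref{lem:positivity} this number is non-negative. The graphs of any two maps $\sph^2\to\Sigma$ have intersection number zero, so the outgoing caps $v$ and $v_y$ have intersection number $-\ell(x_r,y)$. They are distinct and they meet at $s=+\infty$, so this number is positive. Therefore $\ell(x,y)\leq\ell(x_r,y)<0$. In particular $x\notin F$.

For large $k$, each $z\in F$ has an outgoing cap for $\cD_k$, by the implicit function theorem. Intersecting it with $v_k$ gives $-\ell(x,z)\geq0$.
\end{proof}

\subsection{From non-degenerate to arbitrary Hamiltonians}

Let $\Sigma$ be closed and let $H$ be arbitrary. The set of its (contractible) fixed points is compact. Choose finite subsets $Q_1\subset Q_2\subset\cdots$ with dense union, and non-degenerate Hamiltonians $H_k\to H$ for which the trajectories of the points of $Q_k$ are still orbits. To obtain $H_k$, first make these orbits non-degenerate by a perturbation vanishing to first order along them, and then perturb generically away from them. We have $c(H_k)\to c(H)$, and every fixed point of $\phi_H^1$ is a limit of fixed points of $\phi^1_{H_k}$.

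\begin{prop}\label{prop:lower}
For every finite positively linked set $F$, the set
$$Y_F=\{y\ :\ \rho(y)\leq0,\ \ \cA_H(y)\geq c(H),\ \ F\cup\{y\}\text{ is positively linked}\}$$
is compact and non-empty.
\end{prop}

\begin{proof}
Approximate $F$ by sets $F_k\subset Q_k$ of the same cardinality. They are positively linked for large $k$ by Lemma \ref{lem:stability}. Apply Lemma \ref{lem:A} to $H_k$ and $F_k$, and let $y$ be a limit point of the resulting fixed points. Then $\rho(y)\leq0$ and $\cA_H(y)\geq c(H)$. The set $F\cup\{y\}$ is positively linked: this is clear if $y\in F$, and follows from Lemma \ref{lem:stability} otherwise. The same two cases show that $Y_F$ is closed.
\end{proof}

\begin{prop}\label{prop:upper}
There is a compact positively linked set $X_\infty$ of negative fixed points, all of action at most $c(H)$, with the following property. Let $y$ be a fixed point with $\cA_H(y)>c(H)$, and let $F\subset X_\infty$ be a finite, possibly empty, set such that $F\cup\{y\}$ is unlinked. Then some $x\in X_\infty\setminus F$ satisfies $\ell(x,y)<0$ and $\ell(x,z)=0$ for all $z\in F$.
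\end{prop}

\begin{proof}
Apply the map of Theorem \ref{theo:optimal} to a PSS cycle of $H_k$. By (F3), we get a PSS cycle $\sigma_k$ of action $c(H_k)$. Let $X_k$ be the set of its orbits. It is positively linked by Lemma \ref{lem:positivity}, and its points are negative by \eqref{eq:index}. After passing to a subsequence, $X_k$ converges in the Hausdorff topology to a compact set $X_\infty$. By Lemma \ref{lem:stability}, $X_\infty$ is a positively linked set of negative fixed points of action at most $c(H)$.

Approximate $y$ and $F$ by $y_k\in Q_k$ and $F_k\subset Q_k$. For large $k$ the set $F_k\cup\{y_k\}$ is unlinked, $\cA_{H_k}(y_k)>c(H_k)$, and the points of $F_k$ have index $\geq0$ by \eqref{eq:index}. Lemma \ref{lem:B} gives points $x_k\in X_k$, and we take a limit point $x\in X_\infty$. Comparing actions shows that $x\neq y$, so $\ell(x,y)<0$ by Lemma \ref{lem:stability}. Hence $x\notin F$, and the same lemma gives $\ell(x,z)\leq0$ for $z\in F$. These numbers vanish because $X_\infty$ is positively linked.
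\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main} for closed surfaces]
Let $X$ be a maximal set in the family defining $\cP$, or in the family defining $\cP^-$. As $F$ ranges over the finite subsets of $X$, the compact sets $Y_F$ are non-empty, and they decrease when $F$ increases. So they have a common point $y$. This point is negative and $X\cup\{y\}$ is positively linked. By maximality $y\in X$, and thus $\sup_X\cA_H\geq c(H)$.

Conversely, extend $X_\infty$ to a maximal set $X$ in either family. By Proposition \ref{prop:upper} with $F$ empty, a fixed point of action greater than $c(H)$ has negative linking number with a point of $X_\infty$. It therefore cannot lie in $X$, and $\sup_X\cA_H\leq c(H)$.
\end{proof}

\subsection{The plane}\label{sec:plane}

Let $H$ be supported in an open round disk $D\subset\R^2$. View $D$ also as a subset of a large flat torus $\T=\R^2/L\Z^2$. The following lemma reduces Theorems \ref{theo:main} and \ref{theo:N} on the plane to the case of closed surfaces.

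\begin{lemma}\label{lem:plane}
For large $L$, each of $\cP(H)$, $\cP^-(H)$, $\cN(H)$ and $c(H)$ has the same value on $\R^2$ and on $\T$.
\end{lemma}

\begin{proof}
Let $F\subset D$ be finite and positively linked in $\T$ or in $\R^2$. In the first case, lifting the capping disks to $\R^2$ only removes intersections. In both cases, we can then compose them with an orientation preserving diffeomorphism $\R^2\to D$ which fixes the trajectories of $F$. So the capping disks can be chosen in $D$, and then any points outside $D$ can be added to $F$, with constant disks. On either surface, the maximal sets thus consist of the complement of $D$, where action and rotation number vanish, together with a set which is maximal in $D$. This proves the statement for $\cP$ and $\cP^-$. For $\cN$ it is proved in \cite[Section 4.2.2]{HLS}.

For $c$ we use the standard comparison of Floer theory with generating functions. The graph of $\phi^1_H$ lifts under the symplectic covering $T^*\T\to\overline\T\times\T$. Schwarz's invariant is the minimax of the top class for a generating function of this lift, normalized so that its critical values are the actions. This follows by identifying Hamiltonian spectral invariants with the Lagrangian invariants of the diagonal \cite{LZ}, and Lagrangian invariants in a cotangent bundle with those of generating functions \cite{MO,MVZ}.

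Now take a generating function $S$ on $\R^2\times\R^N$ which equals a fixed quadratic form over the complement of a large disk, as in \cite[Section 5.1]{HLS}. It defines generating functions over $\sph^2$ and, for large $L$, over $\T$, and the second is the pull-back of the first by the collapsing map $\T\to\sph^2$. For $\lambda<0$, the part of the base where $S$ is that quadratic form contributes nothing to the cohomology $H^*(S^\lambda,S^{-\infty})$ of the sublevel sets. So the collapsing map induces an isomorphism on these groups. It also preserves the unit class. The two minimax values of the unit are both $\leq0$, and hence they agree. The minimax of the top class for $\phi$ is minus that of the unit for $\phi^{-1}$ \cite{viterbo}, so these agree as well.
\end{proof}

\subsection{Byproducts: the inequality $\cN\leq c$ and coefficients}\label{sec:byproducts}

\begin{proof}[Proof of the first part of Theorem \ref{theo:N}]
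We may assume that $\Sigma$ is closed. Let $Z$ be maximal among the subsets of $X_\infty$ in which all linking numbers vanish. It is a negative unlinked set, so by (U2) it lies in a maximal negative unlinked set $Z'$. It suffices to show that $\cA_H\leq c(H)$ on $Z'$.

Suppose that $y\in Z'$ has action greater than $c(H)$. The set $W=\{x\in X_\infty:\ell(x,y)<0\}$ is compact and disjoint from $Z$. For each finite $F\subset Z$, the points of $W$ having linking number zero with all points of $F$ form a closed set, which is non-empty by Proposition \ref{prop:upper}. By compactness, some $x\in W$ has linking number zero with all points of $Z$. This contradicts the maximality of $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fields}]
The proofs of Lemma \ref{lem:A} and Proposition \ref{prop:lower} are valid over $\F$, so $c_\F\leq\cP=c$. For the other inequality we may assume, by continuity, that $H$ is non-degenerate.

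Let $\xi$ be a cocycle as in (F2), and let $\Pi$ be given by Theorem \ref{theo:optimal}. By gluing, $\xi\circ\Pi$ counts modulo $2$ the outgoing caps through a point $p$ for some regular datum $\cD$. Let $x$ have index $2$ and action less than $c(H)$. Since $\partial\Pi=\Pi\partial=0$, the chain $\Pi x$ is a cycle of action less than $c(H)$. It does not represent the fundamental class, so it is a boundary, and $\xi(\Pi x)=0$. Hence $x$ has an even number of caps for $\cD$ through $p$.

We claim that it has at most one. By Lemmas \ref{lem:design} and \ref{lem:rank}, $x$ has a regular incoming cap for some datum. Gluing it to two distinct outgoing caps through $p$ would give two distinct solutions $\sph^2\to\Sigma$ of one equation, both equal to $p$ at $s=+\infty$. Their graphs have intersection number zero, which contradicts Lemma \ref{lem:positivity}.

So $x$ has no such cap. The signed count of caps for $\cD$ through $p$ is therefore a cocycle over $\F$ which vanishes on all chains of action less than $c(H)$. It does not vanish on the fundamental class, and hence $c_\F(H)\geq c(H)$.
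\end{proof}

\section{Counter-example to the formula $c=\cN$}\label{sec:counter}

We prove the second part of Theorem \ref{theo:N}. The example consists of $n$ long thin ridges of height $h$, switched on one after the other. At most two ridges meet at any point, and this will bound $\cN$ by $2h$. On the other hand, one orbit visits all the ridges, and its action will bound $c$ from below.

\subsection{The Hamiltonian}

Fix $n\geq3$ and put $v_j=e^{-i\pi j/n}\in\C=\R^2$ for $1\leq j\leq n$. Choose lines $L_j$ of direction $v_j$, no three of them concurrent. Let $p_j=L_j\cap L_{j+1}$, with indices modulo $n$, and write $p_j-p_{j-1}=\tau_jv_j$. Let $a$ be the algebraic area enclosed by the polygon $p_1\cdots p_n$. Define coordinates $(\xi_j,\eta_j)$ by $z=p_j+(\xi_j+i\eta_j)v_j$. We now make three choices, in this order.
\begin{enumerate}
\item Choose $\delta>0$ such that no three of the strips $S_j=\{|\eta_j|\leq\delta\}$ meet. The parallelograms $S_j\cap S_k$ are then pairwise disjoint.
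\item Choose $h>|a|$, and smooth functions $V_j:\R\to[0,h]$ which are positive exactly on $(-\delta,\delta)$ and have a single critical point there, of value $h$. We require $V_j(0)\geq h/2$ and $V_j'(0)=-\tau_j$.
\item Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$, with $\chi'\neq0$ elsewhere. For a large $R$, put $H_j=V_j(\eta_j)\chi(\xi_j/R)$.
\end{enumerate}
Let $H(t,z)=\sum_jb_j(t)H_j(z)$, where $b_j\geq0$ has integral $1$ and is supported in the $j$-th time interval $(\frac{j-1}{n},\frac jn)$. Where $|\xi_j|<R$, the Hamiltonian vector field of $H_j$ is $-V_j'(\eta_j)v_j$.

\begin{lemma}\label{lem:ridges}
For large $R$ the following hold.
\begin{enumerate}
\item Some fixed point has action at least $(\frac n2-1)h$.
\item Any two fixed points have non-negative linking number.
\item Let $X_0$ be the set where all the $H_j$ vanish. A fixed point outside $X_0$ whose linking number with every point of $X_0$ is zero has action $h$ or $2h$.
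\end{enumerate}
\end{lemma}

We postpone the proof and first deduce the theorem.

\begin{proof}[Proof of the second part of Theorem \ref{theo:N}]
Replacing $H(t,z)$ by $\lambda^2H(t,z/\lambda)$ multiplies all actions by $\lambda^2$ and preserves braids. So, after rescaling $h$ accordingly, we may regard $H$ as supported in the given disk of $\Sigma$, and we include the complement of this disk in $X_0$. Linking numbers are unchanged.

By Proposition \ref{prop:upper} (and Lemma \ref{lem:plane} if $\Sigma=\R^2$), a fixed point of action greater than $c(H)$ would have negative linking number with another one. The first two points of Lemma \ref{lem:ridges} therefore give $c(H)\geq(\frac n2-1)h$. Since $\bar H$ is supported in a disk, $c(\bar H)\geq0$ \cite[Section 3.1]{HLS}. Hence $\gamma(H)\geq c(H)$.

The Hamiltonian vanishes to infinite order on $X_0$, so $X_0$ is a negative unlinked set on which the action is zero. By (U2) it lies in a maximal negative unlinked set, and also in a maximal unlinked set. By the third point of Lemma \ref{lem:ridges}, the action takes values in $[0,2h]$ on both. Thus $\cN(H)$ and $\Lambda(H)$ are at most $2h\leq\frac4{n-2}\,c(H)$, and it remains to take $n$ large.
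\end{proof}

\subsection{Proof of Lemma \ref{lem:ridges}}

We first locate the orbits. The vector fields of the $H_j$ are bounded independently of $R\geq1$, so all trajectories of $H$ have length at most a constant $C$. Each non-constant orbit of $H_j$ is a closed level curve containing a segment of length $2R$, and so has period greater than $1$ for large $R$. A non-constant orbit of $H$ must therefore move during at least two of the time intervals, and hence it meets one of the parallelograms. Consequently all non-constant orbits lie in a round disk $B$ which does not depend on $R$. Take $R$ so large that $|\xi_j|<R$ on $B$ for all $j$. Then every orbit in $B$ is a closed polygon whose $j$-th side is a multiple of $v_j$, possibly zero.

\medskip\noindent\textbf{1.} The polygon $p_1\cdots p_n$ is an orbit. Its action is $\sum_jV_j(0)-a\geq(\frac n2-1)h$.

\medskip\noindent\textbf{2.} An orbit which is not contained in $B$ is constant, and has linking number zero with all the others. So let $x\neq y$ be orbits in $B$, and let $\vartheta(t)$ be a continuous argument of $x(t)-y(t)$. During the $j$-th time interval this difference moves parallel to $v_j$ without vanishing. Hence the integer
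$$k_j=\Big\lfloor\frac{\vartheta(t)}\pi+\frac jn\Big\rfloor$$
is constant on the closure of that interval. Comparing at the common end-points, and using $\vartheta(1)=\vartheta(0)+2\pi\ell(x,y)$, we get
$$k_1\leq k_2\leq\dots\leq k_n\leq\Big\lfloor\frac{\vartheta(1)}\pi+\frac{n+1}n\Big\rfloor=k_1+2\ell(x,y)+1 .$$
As $\ell(x,y)$ is an integer, it is non-negative.

\medskip\noindent\textbf{3.} A constant orbit is a critical point of every $H_j$, so each $H_j$ takes the value $0$ or $h$ there. It lies in at most two strips. If it is outside $X_0$, its action is thus $h$ or $2h$. It remains to show that a non-constant orbit $y$ has non-zero linking number with some point of $X_0$.

Since the directions $v_j$ are pairwise independent, the polygon $y$ has at least three non-zero sides. Consider one of them, with index $j$, and let $k$ and $l$ be the indices of the non-zero sides which precede and follow it cyclically. The indices $j,k,l$ are distinct, and the side runs inside $S_j$ from $S_j\cap S_k$ to $S_j\cap S_l$. Choose a segment $T$ across $S_j$, parallel to $v_k$ and just beyond $S_j\cap S_k$, which separates these two parallelograms in $S_j$ and meets no other strip. Its end-points $q$ and $q'$ lie in $X_0$. The other non-zero sides of $y$ lie in other strips, so $y$ crosses $T$ exactly once, and transversally. Therefore $\ell(y,q)-\ell(y,q')=\pm1$, and one of these two linking numbers is non-zero. \hfill$\Box$

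\end{document}
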